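\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb, mathtools, enumitem, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\BV}{BV}

\title[Non-attractive particle approximations]{Convergence rate for non-attractive particle approximations of scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

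\begin{document}

\begin{abstract}
We prove that one-dimensional driven lattice gases converge to the entropy solution of a scalar conservation law, also after shocks have formed, without assuming attractiveness and without adding viscosity. The jump rates must be local and nondegenerate and leave a finite-range Gibbs measure invariant, and the flux must be convex or concave. The convergence has an algebraic rate which is uniform over all initial configurations. An example with a cubic flux shows that the convexity assumption cannot be removed. As an application, we derive the Lighthill--Whitham--Richards model and its vehicle trajectories from traffic models with no comparison principle.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the derivation of the conservation law
\begin{equation} \label{eq:cl}
    \partial_t u + \partial_x f(u) = 0, \qquad u(0) = u_0, \qquad x \in \T = \R/\Z,
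\end{equation}
from a system of many particles. \O rke \cite{orke} approximates such equations by a deterministic particle scheme which includes the Follow-the-Leader model of traffic. He obtains the rate $1/2$ from an approximate entropy inequality and Kuznetsov's lemma. His argument rests on the monotone structure of the scheme, which gives a maximum principle, a bound on the total variation and an inequality for every Kruzhkov entropy.

For random particle systems the corresponding property is called \emph{attractiveness}: the dynamics preserves the sitewise order of configurations. It is just as central there, and it is fragile. In the totally asymmetric exclusion process it is lost as soon as the rate of an allowed jump depends on the surrounding particles. Whether non-attractive systems follow the entropy solution once shocks have formed is a long-standing question in the theory of hydrodynamic limits; see \cite{kipnis_landim, fritz, fritz_toth}. We answer it for convex and concave fluxes, for systems of the following kind. Fix integers $K, R \geq 1$.

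\begin{enumerate}[label=\textbf{Step \arabic*.}]
    \item \textit{Initial configuration}. Place $\eta_0(x) \in \{0, \dots, K\}$ particles at each site $x$ of $\T_N = \Z/N\Z$, in an arbitrary deterministic or random way.

    \item \textit{Particle dynamics}. In the configuration $\eta$, a particle jumps from $x$ to $x+z$, where $0 < |z| \leq R$, at rate $c_z(\tau_x \eta)$. Here $\tau_x\eta = \eta(x + \cdot)$. The function $c_z \geq 0$ depends on the sites in $[-R, R]$, and vanishes if $\eta(0) = 0$ or $\eta(z) = K$. We write $\eta^{x,y}$ for the result of moving one particle from $x$ to $y$, and $\eta_t$ for the configuration at time $t$.

    \item \textit{Counting of particles}. Define $h(t,x)$ for $x \in \Z$ by
    \begin{equation*}
        h(t,x) - h(t,x-1) = \eta_t(x), \qquad h(t,0) = -J(t),
    \end{equation*}
    where $J(t)$ is the net number of particles that have crossed from left to right between the sites $0$ and $1$. Interpolate linearly in $x$, and set
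    \begin{equation*}
        h^N(t,x) = \frac{h(Nt,Nx)}{N}, \qquad u^N(t,x) = \frac{h(Nt, Nx+\ell) - h(Nt, Nx-\ell)}{2\ell},
    \end{equation*}
    with $\ell = \lfloor N^{1/100} \rfloor^8$. Thus $u^N$ is the density averaged over $2\ell$ sites.
\end{enumerate}

We make two assumptions on the rates.
\begin{enumerate}[label=(A\arabic*)]
    \item If $\eta(0) > 0$ and $\eta(1) < K$, then at least one of the transitions $\eta \to \eta^{0,1}$ and $\eta^{0,1} \to \eta$ has positive rate.
    \item There is a function $U$ of the sites in $[0,R]$ such that the probability measure $\nu^N(\eta) \propto \exp(-\sum_{x \in \T_N} U(\tau_x\eta))$ is invariant for all large $N$.
\end{enumerate}
Let $\nu_\beta$ be the Gibbs measure on $\Z$ with interaction $U$ and chemical potential $\beta$. The flux $f \colon [0,K] \to \R$ is the mean current as a function of the density:
\begin{equation} \label{eq:flux}
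    f(\rho) = \sum_z z\, \nu_\beta(c_z) \quad \text{when} \quad \rho = \nu_\beta(\eta(0)), \qquad f(0) = f(K) = 0.
\end{equation}

\subsection{Main results}

Given the entropy solution $u$ of \eqref{eq:cl}, let $\bar h$ be the Lipschitz function on $[0,\infty) \times \R$ with $\partial_x \bar h = u$, $\partial_t \bar h = -f(u)$ and $\bar h(0,0) = 0$.

\begin{theorem}[Main Theorem] \label{thm:main}
    Assume \textup{(A1)} and \textup{(A2)}, and let $f$ be convex or concave. There is $\alpha > 0$ such that for every $T > 0$,
    \begin{equation} \label{eq:main}
        \E \norm{h^N - \bar h}_{L^\infty([0,T] \times [0,1])} \leq C \Bigl( \E \norm{h^N(0) - \bar h(0)}_{L^\infty([0,1])} + N^{-\alpha} \Bigr).
    \end{equation}
    The constant $C$ does not depend on $N$, on the law of $\eta_0$, or on the measurable function $u_0 \colon \T \to [0,K]$. If $f''$ has no zero in $[0,K]$, one can take $\alpha = 1/4800$.
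\end{theorem}

In particular, if the initial empirical density converges weakly to $u_0$ in probability, then the empirical density at time $Nt$ converges weakly to $u(t)$ in probability, for every $t > 0$. No local equilibrium is assumed at time zero. For data of bounded variation, the density converges strongly and individual particles converge as well.

\begin{corollary} \label{cor:main}
    In the setting of Theorem~\ref{thm:main}, let $f''$ have no zero in $[0,K]$, let $u_0 \in \BV(\T)$, and suppose that the initial error in \eqref{eq:main} is $O(N^{-\alpha})$.
    \begin{enumerate}[label=(\roman*)]
        \item We have $\E \norm{u^N - u}^2_{L^2((0,T) \times \T)} \leq C N^{-\alpha}$.
        \item Let $K = 1$, let all jumps have length one, and let $\inf u_0 > 0$. Denote by $X^i(t) \in \Z$ the position of the $i$-th particle, with $X^i(0) \in [1,N]$. Define the particle path $x^i_t$ by $\bar h(t, x^i_t) = \bar h(0, X^i(0)/N)$. Then
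        \begin{equation*}
            \E \max_i \sup_{t \leq T} \bigl| N^{-1} X^i(Nt) - x^i_t \bigr| \leq C N^{-\alpha}.
        \end{equation*}
    \end{enumerate}
\end{corollary}

No mass crosses the curves $x^i_t$, so they are the trajectories of $\dot x = f(u)/u$ studied in \cite{fmo}. Part (ii) is the analogue, for the present systems, of the convergence of flows asked about at the end of \cite{orke}.

\subsection{Illustrative example}

For a general flux the conclusion of Theorem~\ref{thm:main} is false.

\begin{proposition} \label{prop:counter}
    There is a system satisfying \textup{(A1)} and \textup{(A2)}, with flux $f(\rho) = \rho(1-\rho)(4\rho-1)$, which does not converge to the entropy solution.
\end{proposition}

\begin{proof}
    Let $K = 1$ and $s_x = \eta(x-1) + \eta(x+2)$. If $s_x = 0$, a particle may cross the bond $(x,x+1)$ only to the left, at rate $1$. Otherwise it may cross only to the right, at rate $2s_x - 1$. Then (A1) holds. Under the uniform measure, the rate of entering $\eta$ minus the rate of leaving it is
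    \begin{equation*}
        \sum_{x \in \T_N} (2s_x - 1)\bigl(\eta(x+1) - \eta(x)\bigr) = 0.
    \end{equation*}
    Hence (A2) holds with $U = 0$, and \eqref{eq:flux} gives the stated flux.

    Let $N$ be even, fill the sites $1, \dots, N/2$, and let $u_0$ be the indicator function of $(0,1/2)$. The initial error is zero. No jump is possible near the left end of the block until a disturbance arrives from the right end. By Lemma~\ref{lem:speed} below, there is $t_0 > 0$ such that $h^N(t,0) = 0$ for all $t \leq t_0$, with probability tending to one. However, the entropy solution of the Riemann problem with left state $0$ and right state $1$ has flux $\min_{[0,1]} f < 0$ through the origin. Hence $\bar h(t,0) = -t \min_{[0,1]} f > 0$ for small $t > 0$.
\end{proof}

\subsection{Comparison to earlier work}

The convergence results for deterministic particle schemes in \cite{francesco_rosini, orke, francesco} use a maximum principle and a total variation bound. For random systems, convergence to the entropy solution was proved under attractiveness by Rezakhanlou \cite{rezakhanlou}; see also \cite{rost, seppalainen, bgrs}. Yau's relative entropy method \cite{yau} does not need attractiveness, but it applies only while the limit is smooth. The closest results are due to Fritz \cite{fritz} and Fritz and T\'oth \cite{fritz_toth}, who pass through shocks by compensated compactness. They add a symmetric dynamics which runs faster than the original one by a factor much larger than $\sqrt N$. We know of no earlier result beyond shocks for a general class of non-attractive systems without such an artificial viscosity.

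The difficulty is to exclude oscillations of the density on the scales between $\sqrt N$ and $N$ sites, which the Dirichlet form does not control. Our proof uses only the thermodynamic entropy, and has three parts.

First, we bound the entropy \emph{created} in a space-time triangle of height $\lambda$ by $\eps\lambda$, where $\eps$ is a negative power of $N$ independent of $\lambda$. The sides of the triangle move faster than information, and the mass which crosses them is controlled by an exact eigenvalue identity. Second, we sum this bound over the $O(\log N)$ dyadic scales. This gives an entropy inequality which holds for all Lipschitz test functions at once, so the test function may depend on the random trajectory. Third, we choose a test function built from $h^N$.

Several ingredients have known origins. The use of the Dirichlet form goes back to Guo, Papanicolaou and Varadhan \cite{gpv}. That the creation of entropy is exponentially unlikely is the idea of Jensen and Varadhan \cite{jensen, varadhan}, who treated the totally asymmetric simple exclusion process. Lemma~\ref{lem:G} is a form of the thermodynamic identities in \cite{toth_valko}, and the exponent in Lemma~\ref{lem:step} agrees with the prediction of ballistic fluctuation theory \cite{doyon_myers}. That one entropy suffices for a convex flux is due to Panov \cite{panov}. Our Lemma~\ref{lem:kuznetsov} is a quantitative version of the argument of De Lellis, Otto and Westdickenberg \cite{dow}.

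\subsection{Application to traffic modelling}

Let $K = 1$, and let vehicles move one site to the right at rate
\begin{equation*}
    c_1(\eta) = \eta(0)(1-\eta(1)) \bigl[ 1 + \delta(1 - \eta(-1) - \eta(2)) + \vartheta(\eta(-1) - \eta(2)) \bigr],
\end{equation*}
where $|\delta|, |\vartheta| < 1$. This is the model of Katz, Lebowitz and Spohn \cite{kls}. For $\delta = \vartheta$, drivers react only to the traffic ahead, as in \cite{antal_schutz}. The model is attractive only if $\delta = \vartheta = 0$, and for $\vartheta < |\delta|$ it does not preserve the order of the functions $h$ either.

Assumption (A2) holds with $U = b\,\eta(0)\eta(1)$, where $e^b = (1+\vartheta)/(1-\vartheta)$. The flux is
\begin{equation*}
    f(\rho) = \mathsf p \Bigl[ 1 + \vartheta + (\delta - \vartheta)\frac{\mathsf p}{\rho} - (\delta + \vartheta)\frac{\mathsf p}{1-\rho} \Bigr], \quad
    \mathsf p = \frac{2\rho(1-\rho)}{1 + \sqrt{1 - 4(1-e^{-b})\rho(1-\rho)}}.
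\end{equation*}
For $\vartheta = 0$ it equals $\rho(1-\rho)(1 + \delta(1-2\rho))$, and $f'' < 0$ on $[0,1]$ if $|\delta| < 1/3$. This persists for small $\vartheta$. For such parameters, Theorem~\ref{thm:main} and Corollary~\ref{cor:main} give convergence of densities and trajectories to the Lighthill--Whitham--Richards model, through the formation of jams.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects facts about conservation laws and Gibbs measures, and Section~\ref{sec:system} constructs the particle system. Local equilibrium is proved in Section~\ref{sec:apriori}. The entropy inequality, which is the main step, is derived in Section~\ref{sec:pde}. Section~\ref{sec:rate} proves the main results, and Section~\ref{sec:future} lists open problems.

\section{Preliminaries} \label{sec:prelim}

Constants $c, C > 0$ may depend on the rates, on $U$ and on $T$, but not on $N$ or on the law of $\eta_0$. We always take $N$ large. A function is \emph{local} if it depends on finitely many sites.

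\subsection{Scalar conservation laws} \label{subsec:cl}

We use the following standard facts; see \cite{evans, holden_risebro}. The entropy solution obeys the maximum principle, and its total variation does not increase. The function $\bar h$ is the viscosity solution of $\partial_t \bar h + f(\partial_x \bar h) = 0$. For convex $f$ it is given by the Hopf--Lax formula
\begin{equation} \label{eq:hopf_lax}
    \bar h(t,x) = \min_y \Bigl\{ \bar h(0,y) + t f^*\Bigl(\frac{x-y}{t}\Bigr) \Bigr\}, \qquad f^*(s) = \max_{\rho \in [0,K]} \bigl(s\rho - f(\rho)\bigr).
\end{equation}
The difference of two such solutions at $(t,x)$ is at most their largest initial difference within distance $t \max |f'|$ of $x$. Reflecting space replaces $f$ by $-f$ and preserves (A1) and (A2). We may therefore assume that $f$ is convex.

\subsection{Gibbs measures}

For an interval $I \subset \Z$, let $|\eta|_I = \sum_{x \in I} \eta(x)$, and let $H_I(\eta)$ be the sum of $U(\tau_x\eta)$ over all $x$ with $[x,x+R] \subset I$. Cutting $I$ in two, or changing one site, changes the energy by $O(1)$.

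For any field $(\beta_x)_{x \in \Z}$ there is a unique Gibbs measure with formal weight $\exp(-\sum_x U(\tau_x\eta) + \sum_x \beta_x \eta(x))$. The following properties are standard \cite{georgii}, and their constants do not depend on the field.
\begin{enumerate}[label=(G\arabic*)]
    \item Given the configuration outside $I$, the law of $\eta|_I$ is within a factor $e^{\pm C}$ of the probability proportional to $\exp(-H_I + \sum_{x \in I} \beta_x \eta(x))$. The same is true of $\nu^N$, with zero field, if $|I| \leq N/2$.
    \item Given the configuration on a half-line, the law on the complementary half-line depends only on the field there and on the $R$ nearest given values. Changing these values changes the law beyond distance $n$ by at most $Ce^{-cn}$ in total variation.
\end{enumerate}
The uniformity in (G1) holds because at most $2R$ terms couple $I$ to its complement. The uniformity in (G2) follows from it by Doeblin's coupling. By (G2) and Azuma's inequality, every local function $\psi$ satisfies
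\begin{equation} \label{eq:azuma}
    \nu_\beta \Bigl( \Bigl| \frac1n \sum_{x=1}^n \psi(\tau_x\eta) - \nu_\beta(\psi) \Bigr| \geq s \Bigr) \leq C e^{-c n s^2}, \qquad \beta \in \R.
\end{equation}

The pressure $P(\beta)$ is characterized by the relation
\begin{equation} \label{eq:pressure}
    \sum_{\eta|_I} e^{-H_I(\eta) + \beta|\eta|_I} = e^{|I| P(\beta) + O(1)},
\end{equation}
which holds uniformly in $I$ and $\beta$ by near-additivity of the energy. We have $P'(\beta) = \nu_\beta(\eta(0))$ and $\frac{d}{d\beta}\nu_\beta(\psi) = \sum_y \Cov_\beta(\psi, \eta(y))$. Moreover $0 < P'' \leq C$. By (G1), $P'(\beta)$ is comparable to $e^\beta$ for $\beta \leq 0$, and $K - P'(\beta)$ is comparable to $e^{-\beta}$ for $\beta \geq 0$.

The transfer matrix is a polynomial in $e^\beta$. It is primitive for $e^\beta > 0$, and at $e^\beta = 0$ its $R$-th power has rank one and nonzero trace. Its leading eigenvalue is thus simple for all $e^\beta \geq 0$, and expectations of local functions are analytic in $e^\beta \in [0,\infty)$. The same applies with particles and holes exchanged. Hence $f$ is analytic on the closed interval $[0,K]$. In particular, if $f$ is convex and not affine, there is $p \geq 1$ with
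\begin{equation} \label{eq:p}
    |f'(\rho) - f'(\rho')| \geq c\,|\rho - \rho'|^p.
\end{equation}
We take $p = 1$ if $f''$ has no zero, and also if $f$ is affine.

\subsection{The entropy pair}

Let $S(\rho) = \sup_\beta (\beta\rho - P(\beta))$. Then $S'$ is the inverse of $P'$, so that
\begin{equation*}
    S'' \geq c, \qquad |S'(\rho)| \leq C + |\log \rho| + |\log (K-\rho)|.
\end{equation*}
Write $Z_{n,m}$ for the sum of $e^{-H_I}$ over the configurations of mass $m$ on an interval $I$ of $n \geq 2$ sites.

\begin{lemma} \label{lem:canonical}
    For $0 \leq m \leq Kn$ we have $Z_{n,m} \geq \exp(-nS(m/n) - C\sqrt n \log n)$. If $0 < m < Kn$ and $\beta = S'(m/n)$, then $\nu_\beta(|\eta|_I = m) \geq \exp(-C\sqrt n \log n)$.
\end{lemma}

\begin{proof}
    Adding or removing one particle shows that $Z_{n,m'}$ and $Z_{n,m'+1}$ differ by a factor of at most $Cn$. Let $0 < m < Kn$, so that $|\beta| \leq C \log n$. By (G1) and \eqref{eq:pressure},
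    \begin{equation*}
        \nu_\beta(|\eta|_I = m') = Z_{n,m'}\, e^{\beta m' - nP(\beta) + O(1)}.
    \end{equation*}
    These probabilities therefore differ by at most a factor $n^C$ for consecutive $m'$. By \eqref{eq:azuma}, one of them with $|m' - m| \leq C\sqrt n$ is at least $c/\sqrt n$. Both claims follow. The cases $m = 0$ and $m = Kn$ follow from $m = 1$ and $m = Kn-1$, because $nS(m/n)$ changes by $O(\log n)$.
\end{proof}

Let $H(\xi) - H(\eta)$ denote the finite difference of the total energies of two configurations which agree outside a finite set. Define the local function
\begin{equation*}
    \chi(\eta) = \sum_z \Bigl( c_z(\eta^{z,0})\, e^{-(H(\eta^{z,0}) - H(\eta))} - c_z(\eta) \Bigr),
\end{equation*}
where the first term is omitted if the move is impossible. Let $L_0$ be the part of the generator which describes jumps from the origin. A change of variables gives $\nu_\beta(L_0\psi) = \nu_\beta(\psi\chi)$, and likewise for $\nu^N$.

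\begin{lemma} \label{lem:G}
    There is a local function $g$ such that $\chi = g \circ \tau_1 - g$. The function $G(\beta) = \nu_\beta(g)$ satisfies $G'(\beta) = f(P'(\beta))$.
\end{lemma}

\begin{proof}
    Assumption (A2) says that $\sum_{x \in \T_N} \chi(\tau_x\eta) = 0$. Hence $\chi$ vanishes on the empty configuration, and $\sum_{x \in \Z} \chi(\tau_x\eta) = 0$ for every finitely supported $\eta$. For such $\eta$, set
    \begin{equation*}
        g(\eta) = \sum_{x < 0} \chi(\tau_x\eta) = -\sum_{x \geq 0} \chi(\tau_x\eta).
    \end{equation*}
    The first expression does not depend on sites far to the right, and the second does not depend on sites far to the left. So $g$ is local, and $g \circ \tau_1 - g = \chi$. Finally, since $\nu_\beta(\chi) = 0$ and correlations decay exponentially,
    \begin{equation*}
        G'(\beta) = \sum_y y \Cov_\beta\bigl(g \circ \tau_1 - g, \eta(y)\bigr) = \sum_y y\, \nu_\beta\bigl(L_0 \eta(y)\bigr) = \sum_z z\, \nu_\beta(c_z). \qedhere
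    \end{equation*}
\end{proof}

Set $q(\rho) = S'(\rho) f(\rho) - G(S'(\rho))$. Lemma~\ref{lem:G} gives $q' = S'f'$, so $(S,q)$ is an entropy pair. By the bound on $S'$, both functions are continuous on $[0,K]$, and
\begin{equation} \label{eq:modulus}
    |S(\rho) - S(\rho')| + |q(\rho) - q(\rho')| \leq C \bigl( |\rho - \rho'| + N^{-1} \bigr) \log N.
\end{equation}

\section{The particle system} \label{sec:system}

\subsection{Construction}

Attach to each pair $(x,z)$ a Poisson clock of rate $c_* = \max_{z,\eta} c_z(\eta)$, whose rings carry independent uniform marks in $[0,1]$. At a ring, perform the jump from $x$ to $x+z$ if the mark is less than $c_z(\tau_x\eta)/c_*$. A ring at $x$ reads and changes only sites within distance $R$ of $x$. A \emph{chain} is a sequence of rings at increasing times, with consecutive sites at most $2R$ apart. Information can travel only along chains.

\begin{lemma} \label{lem:speed}
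    There is an integer $\Lambda$ with the following property. In a time interval of length $s$, the probability that some chain starting within $2R$ of a given site travels a distance $\Lambda s/2$ is at most $Ce^{-s}$.
\end{lemma}

\begin{proof}
    Such a chain has at least $n = \lceil \Lambda s/(4R) \rceil$ rings. The expected number of chains with $n$ rings and such a starting point is at most $C (C_1 s)^n / n! \leq C(eC_1 s/n)^n$, where $C_1$ depends only on $R$ and $c_*$. Take $\Lambda \geq 4R \max\{1, e^2 C_1\}$.
\end{proof}

\subsection{Scales}

We fix
\begin{equation*}
    k = \lfloor N^{1/100} \rfloor, \qquad w = k^6, \qquad r = k^7, \qquad \ell = k^8, \qquad \eps = k^{-1/2}.
\end{equation*}
Note that $k^{-1} \log^2 N \leq C\eps$. In microscopic variables, the local density is
\begin{equation*}
    \bar\eta(t,x) = \frac{h(t,x+\ell) - h(t,x-\ell)}{2\ell},
\end{equation*}
so that $u^N(t,x) = \bar\eta(Nt,Nx)$. We measure $N$-periodic random fields by the averaged norm
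\begin{equation*}
    \norm{Y}_* = \sup_{t_0 \geq 0} \frac{1}{N^2} \int_{t_0}^{t_0+N} \int_0^N \E|Y(t,x)|\, dx\,dt.
\end{equation*}
It does not increase under shifts in space or forward shifts in time. Rounding $x$ to an integer changes $h$ by $O(1)$ and $\bar\eta$ by $O(1/\ell)$. This is negligible in every estimate below, so we treat base points as integers.

\section{A priori estimates} \label{sec:apriori}

Let $\nabla_{x,y}\varphi(\eta) = \varphi(\eta^{x,y}) - \varphi(\eta)$ if the move is possible, and zero otherwise. Write $\nabla_x = \nabla_{x,x+1}$. For an interval $I$, let $\mathcal F_I$ be the $\sigma$-algebra generated by $|\eta|_I$ and the configuration outside $I$.

We need a mixing inequality whose constant is polynomial in $|I|$. Much sharper inequalities are known for many models \cite{lu_yau}. To cover our setting we give a direct proof, which combines the path encoding of Jerrum and Sinclair \cite{jerrum_sinclair} with the mountain climbing argument \cite{gpy}.

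\begin{lemma} \label{lem:mixing}
    If $I$ has $n \leq N/2$ sites, then every function $\varphi$ satisfies
    \begin{equation*}
        \nu^N \bigl( |\varphi - \nu^N(\varphi \mid \mathcal F_I)| \bigr) \leq C n^4 \sum_{x, x+1 \in I} \nu^N(|\nabla_x \varphi|).
    \end{equation*}
\end{lemma}

\begin{proof}
    Let $\nu$ be the measure $\nu^N$ conditioned on an atom of $\mathcal F_I$. We first claim that, for $x, y \in I$,
    \begin{equation} \label{eq:long}
        \nu(|\nabla_{x,y}\varphi|) \leq C \sum_{x', x'+1 \in I} \nu(|\nabla_{x'}\varphi|).
    \end{equation}
    To pass from $\eta$ to $\eta^{x,y}$, carry the content of the site $x$ to a site next to $y$ by exchanging the contents of neighbouring sites. Then transfer one particle, and carry the rest back. Each exchange takes at most $K$ moves of length one, so each bond is used a bounded number of times. An intermediate configuration arises from $\eta$ by shifting an interval by one step and changing at most three sites. Its weight is therefore comparable to $\nu(\eta)$. Given the bond in use, it determines $\eta$ up to a bounded number of choices. This proves \eqref{eq:long}.

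    Next we connect two distinct configurations $\eta, \xi$ of the atom. Regard $I$ as a cycle. List its sites in order, repeating $x$ exactly $|\xi(x) - \eta(x)|$ times, and give each entry the sign of $\xi(x) - \eta(x)$. This is a cyclic sequence of $n'$ steps $\pm 1$ with sum zero. Start it at a place such that the partial sums $Y_0, \dots, Y_{n'}$ are nonnegative.

    Consider the graph of all pairs $(s,t)$ with $0 \leq s \leq t \leq n'$ and $Y_s = Y_t$. Two pairs are adjacent if both coordinates differ by one. The vertex $(0,n')$ has degree one. The other vertices with $s < t$ and with $s = 0$ or $t = n'$ have degree two. A vertex with $0 < s < t < n'$ has the even degree $d_s d_t + (2-d_s)(2-d_t)$, where $d_s$ counts the neighbours of $s$ at which $Y$ is larger. Every component has an even number of vertices of odd degree. Hence $(0,n')$ is connected to some vertex $(s,s)$.

    To $(s,t)$ associate the configuration $\zeta$ obtained from $\eta$ by carrying out the steps numbered at most $s$ or greater than $t$. It lies sitewise between $\eta$ and $\xi$, and it has the same mass. Adjacent vertices give configurations which differ by moving at most one particle. After erasing loops, we have a simple path from $\eta$ to $\xi$.

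    Each $\zeta$ on this path equals $\xi$ on an arc and $\eta$ on the complementary arc, except at two sites. So $\zeta' = \eta + \xi - \zeta$ belongs to the atom, and $\nu(\eta)\nu(\xi) \leq C\nu(\zeta)\nu(\zeta')$. Moreover, $(\zeta,\zeta')$ determines $(\eta,\xi)$ up to $Cn^2$ choices. Summing over $\zeta'$, the pairs whose path visits $\zeta$ have total weight at most $Cn^2\nu(\zeta)$. Therefore
    \begin{equation*}
        \sum_{\eta,\xi} \nu(\eta)\nu(\xi) |\varphi(\eta) - \varphi(\xi)| \leq C n^2 \sum_{x,y \in I} \nu(|\nabla_{x,y}\varphi|).
    \end{equation*}
    Apply \eqref{eq:long} and average over the atoms.
\end{proof}

Let $\mu_t$ be the law of $\eta_t$. For $I = (x,x+n]$, let $\Delta_n(t,x)$ be the $\mu_t$-expectation of the total variation distance between $\mu_t(\cdot \mid \mathcal F_I)$ and $\nu^N(\cdot \mid \mathcal F_I)$. For a local function $\psi$, let $\tilde\psi(\rho)$ be its Gibbs expectation at density $\rho$. At $\rho = 0$ and $\rho = K$, this means its value on the constant configuration.

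\begin{proposition} \label{prop:local_eq}
    For $n \leq 2\ell$ we have $\norm{\Delta_n}_* \leq C/k$. For every local function $\psi$,
    \begin{equation} \label{eq:one_block}
        \Bigl\| \frac1w \sum_{y=1}^w \psi(\tau_{x+y}\eta_t) - \tilde\psi(\bar\eta(t,x)) \Bigr\|_* \leq \frac{C \log N}{k}.
    \end{equation}
\end{proposition}

\begin{proof}
    Let $\varphi_t = d\mu_t/d\nu^N$ and $D_x(t) = \nu^N((\nabla_x \sqrt{\varphi_t})^2)$. Write $\Ent(\cdot \mid \cdot)$ for relative entropy. Since $\nu^N$ is invariant, $-\frac{d}{dt}\Ent(\mu_t \mid \nu^N)$ dominates the Dirichlet form of $\sqrt{\varphi_t}$; see \cite[Appendix~1]{kipnis_landim}. By (A1), this form dominates $c\sum_x D_x(t)$. Every law has relative entropy at most $CN$, so
    \begin{equation*}
        \int_0^\infty \sum_{x \in \T_N} D_x(t)\, dt \leq CN.
    \end{equation*}
    The Cauchy--Schwarz inequality gives $\nu^N(|\nabla_x\varphi_t|) \leq C\sqrt{D_x(t)}$. Hence Lemma~\ref{lem:mixing} yields $\norm{\Delta_n}_* \leq C n^5 N^{-1/2} \leq C/k$.

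    In \eqref{eq:one_block} we may now replace $\mu_t(\cdot \mid \mathcal F_I)$ by $\nu^N(\cdot \mid \mathcal F_I)$, where $I = (x-\ell, x+\ell]$. If $I$ is empty of particles or full, the expression vanishes. Otherwise let $\beta = S'(\bar\eta)$. By (G1) and Lemma~\ref{lem:canonical}, the conditional law on $I$ is at most $e^{C\sqrt\ell \log \ell}$ times the marginal of $\nu_\beta$. By \eqref{eq:azuma}, the expression exceeds $s$ in absolute value with conditional probability at most $Ce^{C\sqrt\ell\log\ell - cws^2}$. Its expectation is therefore at most $C(\sqrt\ell \log\ell / w)^{1/2} \leq Ck^{-1}\log N$.
\end{proof}

\section{PDE formulation} \label{sec:pde}

\subsection{Approximate conservation law}

We first show that $h$ is nearly affine on most boxes of size $r$, with the gradient prescribed by the equation.

\begin{proposition} \label{prop:flat}
    For $0 \leq s \leq r$ and $|y| \leq \Lambda r$,
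    \begin{gather}
        \norm{\bar\eta(t+s,x+y) - \bar\eta(t,x)}_* \leq C/k, \label{eq:slow} \\
        \norm{h(t+s,x+y) - h(t,x) - y\,\bar\eta(t,x) + s f(\bar\eta(t,x))}_* \leq C r k^{-1} \log N. \label{eq:flat}
    \end{gather}
\end{proposition}

\begin{proof}
    The function $h$ is $K$-Lipschitz in $x$, and $\E|h(t+s,x) - h(t,x)| \leq Cs$. Since $r/\ell = 1/k$, this gives \eqref{eq:slow}.

    By \eqref{eq:slow}, it suffices to prove \eqref{eq:flat} for $s = 0$ and for $y = 0$. If $s = 0$, cut the interval between $x$ and $x+y$ into pieces of length $w$ and a remainder. The remainder contributes $O(w) = O(r/k)$. On each piece, use \eqref{eq:one_block} with $\psi = \eta(0)$, and then \eqref{eq:slow}.

    For $y = 0$, let $j(\eta)$ be the rate of jumps across the bond $(0,1)$ to the right minus the rate to the left. This function is local, and $\tilde j = f$. The process
    \begin{equation*}
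        s \mapsto h(t+s,x) - h(t,x) + \int_0^s j(\tau_x \eta_{t+s'})\, ds'
    \end{equation*}
    is a martingale with variance at most $Cs$. Average this over the sites $x+1, \dots, x+w$, which changes $h$ by at most $Kw$. Then use \eqref{eq:one_block} with $\psi = j$, and \eqref{eq:slow}.
\end{proof}

\subsection{Entropy inequality}

Set $F^\pm(\beta) = \Lambda P(\beta) \pm G(\beta)$. By the definitions of $S$ and $q$,
\begin{equation} \label{eq:legendre}
    \beta \bigl( \Lambda\rho \pm f(\rho) \bigr) - F^\pm(\beta) = \Lambda S(\rho) \pm q(\rho) \qquad \text{for } \beta = S'(\rho).
\end{equation}

Let $I = (a,b]$ with $2\Lambda r \leq b-a \leq N/2$. During the time interval $[0,r]$, we move both ends inwards with speed $\Lambda$. This leaves the possibly empty interval $I' = (a',b']$, where $a' = a + \Lambda r$ and $b' = b - \Lambda r$. The masses lost through the two ends are
\begin{equation*}
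    M^- = h(r,a') - h(0,a), \qquad M^+ = h(0,b) - h(r,b').
\end{equation*}
Let $\mathcal G$ be the event that, during $[0,r]$, no chain starting within $2R$ of $a$ or $b$ travels a distance $\Lambda r/2$. On $\mathcal G$, the sites within $2R$ of $[a',b']$ are not influenced by anything outside $I$. Thus $M^\pm$ and $\eta_r|_{I'}$ are determined on $\mathcal G$ by the clocks and by $\eta_0|_I$. We write $\E_\eta$ for the expectation of such quantities when $\eta_0|_I = \eta$.

\begin{lemma} \label{lem:step}
    For all $\beta^-, \beta^+ \in \R$ and every function $\Phi \geq 0$ of the configuration on $I'$,
    \begin{multline*}
        \sum_{\eta|_I} e^{-H_I(\eta)}\, \E_\eta \bigl[ e^{\beta^- M^- + \beta^+ M^+} \Phi(\eta_r|_{I'})\, \mathbf 1_{\mathcal G} \bigr] \\
        \leq e^{C + rF^-(\beta^-) + rF^+(\beta^+)} \sum_{\eta|_{I'}} e^{-H_{I'}(\eta)} \Phi(\eta).
    \end{multline*}
\end{lemma}

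\begin{proof}
    Let $\pi$ be the Gibbs measure on $\Z$ whose field $\beta_x$ equals $\beta^-$ for $x \leq a$, zero on $I$, and $\beta^+$ for $x > b$. Define an auxiliary Markov chain on $I$, driven by the same clocks. At each ring within distance $R$ of $I$, sample the configuration outside $I$ afresh from $\pi(\cdot \mid \eta|_I)$. Then attempt the jump, and discard the outside again. Let $A^-$ and $A^+$ be the net numbers of particles which enter $I$ from the left and from the right up to time $r$.

    On $\mathcal G$, the auxiliary chain has the same $\eta_r|_{I'}$ as the true system, and the same currents at $a'$ and $b'$. Conservation of mass then gives, in terms of the auxiliary chain,
    \begin{equation} \label{eq:M}
        M^- = |\eta_r|_{(a,a']} - A^-, \qquad M^+ = |\eta_r|_{(b',b]} - A^+.
    \end{equation}

    Let $\Psi$ be a function of $\eta|_I$. The semigroup $\Psi \mapsto \E_\eta[e^{-\beta^-A^- - \beta^+A^+}\Psi(\eta_r)]$ of the auxiliary chain has the generator
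    \begin{equation*}
        \mathcal L\Psi = \sum_{x,z} \pi \Bigl( c_z(\tau_x\eta) \bigl[ e^{\beta_{x+z} - \beta_x} \Psi(\eta^{x,x+z}) - \Psi(\eta) \bigr] \Bigm| \eta|_I \Bigr).
    \end{equation*}
    Here the terms with neither $x$ nor $x+z$ in $I$ vanish. Integrate against $\pi$, and change variables from $\eta$ to $\eta^{x,x+z}$ in the first term. The change in the field term of $\pi$ cancels the factor $e^{\beta_{x+z} - \beta_x}$ exactly. For all large $n$, Lemma~\ref{lem:G} therefore gives
    \begin{equation*}
        \pi(\mathcal L\Psi) = \sum_{x=a-n}^{b+n} \pi(\Psi\, \chi \circ \tau_x) = \pi \bigl( \Psi\, (g \circ \tau_{b+n+1} - g \circ \tau_{a-n}) \bigr).
    \end{equation*}
    By (G2), the right-hand side tends to $(G(\beta^+) - G(\beta^-))\,\pi(\Psi)$ as $n \to \infty$. Thus the marginal of $\pi$ on $I$ is a left eigenvector of $\mathcal L$, and
    \begin{equation} \label{eq:eigen}
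        \int \E_\eta \bigl[ e^{-\beta^-A^- - \beta^+A^+} \Psi(\eta_r) \bigr]\, d\pi = e^{r(G(\beta^+) - G(\beta^-))}\, \pi(\Psi).
    \end{equation}

    Take $\Psi(\eta) = \exp(\beta^-|\eta|_{(a,a']} + \beta^+|\eta|_{(b',b]})\, \Phi(\eta|_{I'})$. By (G1), the marginal of $\pi$ on $I$ is proportional to $e^{-H_I}$ up to a factor $e^{\pm C}$. By \eqref{eq:M} and \eqref{eq:eigen}, the left-hand side in the lemma is at most
    \begin{equation*}
        e^{C + r(G(\beta^+) - G(\beta^-))} \sum_{\eta|_I} e^{-H_I(\eta)} \Psi(\eta).
    \end{equation*}
    Cut $I$ at $a'$ and $b'$, and sum over the two outer intervals using \eqref{eq:pressure}.
\end{proof}

Let $\mathcal T_\lambda = \{(s,y) : 0 \leq s \leq \lambda,\ |y| \leq \Lambda(\lambda - s)\}$. The entropy created in the triangle $(t,x) + \mathcal T_\lambda$ is
\begin{equation*}
    \mathcal P_\lambda(t,x) = \sum_\pm \int_0^\lambda (\Lambda S \pm q) \bigl( \bar\eta(t+s, x \pm \Lambda(\lambda - s)) \bigr)\, ds - \int_{-\Lambda\lambda}^{\Lambda\lambda} S(\bar\eta(t,x+y))\, dy.
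\end{equation*}

\begin{proposition} \label{prop:triangle}
    If $\lambda = nr$ for an integer $n \geq 1$, and $2\Lambda\lambda \leq N/2$, then $\norm{(\mathcal P_\lambda)_+}_* \leq C\eps\lambda$.
\end{proposition}

\begin{proof}
    Let $I = (x - \Lambda\lambda, x + \Lambda\lambda]$ be the base of the triangle. Cut it into $2n$ blocks $I_j$ of length $\Lambda r$, with masses $m_j$ at time $t$. Shrink $I$ to the empty interval in $n$ time steps of length $r$. Let $M_i^\pm$ and $\mathcal G_i$ be the lost masses and the event $\mathcal G$ of the $i$-th step, and set $\mathcal G_* = \bigcap_i \mathcal G_i$. With $\mathcal B = \{S'(i/N) : i = 1, \dots, KN-1\}$, define
    \begin{equation*}
        W = \sum_{i=1}^n \sum_\pm \max_{\beta \in \mathcal B} \bigl( \beta M_i^\pm - rF^\pm(\beta) \bigr), \qquad B = \sum_{j=1}^{2n} \Lambda r\, S\Bigl(\frac{m_j}{\Lambda r}\Bigr),
    \end{equation*}
    and $Y = (W - B)_+ \mathbf 1_{\mathcal G_*}$.

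    \emph{Reduction to $Y$.} Let $\rho$ be the value of $\bar\eta$ at the starting point of the side segment that belongs to $M_i^\pm$. Choose $\beta \in \mathcal B$ corresponding to a density within $1/N$ of $\rho$. Then $|\beta| \leq C\log N$, and \eqref{eq:legendre} and \eqref{eq:modulus} give
    \begin{equation*}
        r(\Lambda S \pm q)(\rho) \leq \beta M_i^\pm - rF^\pm(\beta) + C \Bigl( \bigl| M_i^\pm - r(\Lambda\rho \pm f(\rho)) \bigr| + \frac rN \Bigr) \log N.
    \end{equation*}
    By \eqref{eq:flat}, the last term has norm at most $C\eps r$. By \eqref{eq:modulus} and \eqref{eq:slow}, the left-hand side differs from the integral over the segment by at most $C\eps r$ in norm. In the same way, using \eqref{eq:flat} with $s = 0$, the integral over the base differs from $B$ by at most $C\eps\lambda$ in norm. Finally, $|\mathcal P_\lambda| \leq C\lambda$, and $\mathcal G_*$ fails with probability at most $Cne^{-r}$. Therefore
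    \begin{equation} \label{eq:reduction}
        \norm{(\mathcal P_\lambda)_+}_* \leq \norm{Y}_* + C\eps\lambda.
    \end{equation}

    \emph{An exponential moment.} Fix $2n$ values $\beta_i^\pm \in \mathcal B$. Apply Lemma~\ref{lem:step} to the $n$ steps in succession, using the Markov property. This gives
    \begin{equation*}
        \sum_{\eta|_I} e^{-H_I(\eta)}\, \E_\eta \Bigl[ \exp \Bigl( \sum_{i,\pm} \bigl( \beta_i^\pm M_i^\pm - rF^\pm(\beta_i^\pm) \bigr) \Bigr) \mathbf 1_{\mathcal G_*} \Bigr] \leq e^{Cn}.
    \end{equation*}
    There are at most $(KN)^{2n}$ choices of these values. Summing over them,
    \begin{equation*}
        \sum_{\eta|_I} e^{-H_I(\eta)}\, \E_\eta [e^W \mathbf 1_{\mathcal G_*}] \leq N^{Cn}.
    \end{equation*}
    Fix the vector $m = (m_j)$. Let $\kappa_j = e^{-H_{I_j}}/Z_{\Lambda r, m_j}$ on the configurations of mass $m_j$ in $I_j$, and let $\kappa^m$ be the product of these probability measures. By Lemma~\ref{lem:canonical},
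    \begin{equation*}
        \kappa^m \leq \exp\bigl( -H_I + B + Cn\sqrt r \log N \bigr).
    \end{equation*}
    Since $e^Y \leq 1 + e^{W-B}\mathbf 1_{\mathcal G_*}$, we conclude that
    \begin{equation} \label{eq:exp}
        \log \int \E_\eta[e^Y]\, d\kappa^m \leq Cn\sqrt r \log N.
    \end{equation}

    \emph{Passage to the true law.} The variable $Y$ is a function of $\eta_t|_I$ and of the clocks after time $t$, which are independent of $\eta_t$. Let $\mu^m$ be the law of $\eta_t|_I$ given $m$. The variational inequality for relative entropy and \eqref{eq:exp} give
    \begin{equation*}
        \E Y \leq \E \Ent(\mu^m \mid \kappa^m) + Cn\sqrt r\log N.
    \end{equation*}
    Expand the entropy by the chain rule, one block at a time. The vector $m$ and the blocks preceding $I_j$ are $\mathcal F_{I_j}$-measurable, and further conditioning increases the expected relative entropy. Hence
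    \begin{equation*}
        \E \Ent(\mu^m \mid \kappa^m) \leq \sum_j \E \Ent \bigl( \mu_t(\cdot \mid \mathcal F_{I_j}) \bigm| \kappa_j \bigr).
    \end{equation*}
    Let $\theta$ be the total variation distance between $\mu_t(\cdot \mid \mathcal F_{I_j})$ and $\nu^N(\cdot \mid \mathcal F_{I_j})$. By (G1), the first measure can be written as $(1-\theta)\mu' + \theta\mu''$, with probability measures $\mu', \mu''$ and $(1-\theta)\mu' \leq e^C\kappa_j$. Every atom of $\kappa_j$ has weight at least $e^{-Cr}$. By convexity, the relative entropy is therefore at most $C + Cr\theta$. Proposition~\ref{prop:local_eq} now gives
    \begin{equation*}
        \norm{Y}_* \leq Cn \bigl( 1 + r\norm{\Delta_{\Lambda r}}_* + \sqrt r \log N \bigr) \leq C\eps\lambda.
    \end{equation*}
    Insert this in \eqref{eq:reduction}.
\end{proof}

We now return to macroscopic variables and combine all scales.

\begin{theorem} \label{thm:entropy}
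    There is a random variable $\mathcal E \geq 0$ with $\E\mathcal E \leq C\sqrt\eps$ such that, almost surely,
    \begin{equation} \label{eq:entropy}
        \iint S(u^N)\partial_t\varphi + q(u^N)\partial_x\varphi\, dx\,dt \geq -\mathcal E \Lip(\varphi)
    \end{equation}
    for all Lipschitz functions $\varphi \geq 0$ with compact support in $(0,T+1) \times \T$.
\end{theorem}

\begin{proof}
    Let $Q = (S(u^N), q(u^N))$ and $\sigma = \operatorname{div}_{t,x} Q$. We must bound $\av{\sigma,\varphi}$ from above. Set $\lambda_j = 2^j r/N$, and let $j_*$ be the first index with $\lambda_{j_*} \geq \sqrt\eps$. Then $j_* \leq C\log N$ and $\sum_{j \leq j_*} \lambda_j \leq 4\sqrt\eps$. Let $\mathcal A_j$ be the operator which averages a function over $(t,x) + \mathcal T_{\lambda_j}$. These operators commute and preserve positivity. Below, $\norm{\cdot}_1$ is the norm of $L^1((0,T+3) \times \T)$.

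    By the divergence theorem, for almost every $(t,x)$,
    \begin{equation*}
        \mathcal A_j\sigma(t,x) = \frac{\mathcal P_{N\lambda_j}(Nt,Nx)}{N\Lambda\lambda_j^2}.
    \end{equation*}
    So Proposition~\ref{prop:triangle} gives $\E\norm{(\mathcal A_j\sigma)_+}_1 \leq C\eps/\lambda_j$. The integral of $\mathcal A_j\sigma$ over $(0,T+3) \times \T$ is bounded, because $\mathcal A_j\sigma$ is the divergence of a bounded periodic field. Hence
    \begin{equation} \label{eq:scale}
        \lambda_j\, \E\norm{\mathcal A_j\sigma}_1 \leq C(\lambda_j + \eps).
    \end{equation}

    Put $\sigma_j = \mathcal A_j \cdots \mathcal A_0 \sigma$, and decompose
    \begin{equation*}
        \sigma = (\sigma - \sigma_0) + \sum_{j=1}^{j_*} (\sigma_{j-1} - \sigma_j) + \sigma_{j_*}.
    \end{equation*}
    The first term satisfies $|\av{\sigma - \sigma_0, \varphi}| \leq \norm{Q - \mathcal A_0 Q}_1 \Lip(\varphi)$. By \eqref{eq:modulus} and \eqref{eq:slow}, we have $\E\norm{Q - \mathcal A_0Q}_1 \leq C\eps$.

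    For the middle terms, note that $\varphi - \mathcal A_j^*\varphi$ is supported in $(0,T+2) \times \T$ and bounded by $C\lambda_j\Lip(\varphi)$. Since $\sigma_{j-1}$ is an average of translates of $\mathcal A_{j-1}\sigma$,
    \begin{equation*}
        |\av{\sigma_{j-1} - \sigma_j, \varphi}| = |\av{\sigma_{j-1}, \varphi - \mathcal A_j^*\varphi}| \leq C\lambda_{j-1} \norm{\mathcal A_{j-1}\sigma}_1 \Lip(\varphi).
    \end{equation*}
    For the last term we use $0 \leq \varphi \leq C\Lip(\varphi)$, which gives
    \begin{equation*}
        \av{\sigma_{j_*},\varphi} \leq C\norm{(\mathcal A_{j_*}\sigma)_+}_1 \Lip(\varphi).
    \end{equation*}
    Let $\mathcal E$ be the sum of the coefficients of $\Lip(\varphi)$ in these bounds. It does not depend on $\varphi$, and by \eqref{eq:scale},
    \begin{equation*}
        \E\mathcal E \leq C\Bigl( \eps + \sum_{j < j_*} (\lambda_j + \eps) + \frac{\eps}{\lambda_{j_*}} \Bigr) \leq C\sqrt\eps. \qedhere
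    \end{equation*}
\end{proof}

\section{Convergence rate} \label{sec:rate}

The following deterministic lemma takes the place of Kuznetsov's lemma. It needs one entropy and no bound on the total variation. Recall that $f$ is convex and that $p$ is the exponent in \eqref{eq:p}.

\begin{lemma} \label{lem:kuznetsov}
    Let $v$ be $L$-Lipschitz on $[0,T+1] \times \R$, with $\partial_x v \in [0,K]$ and with $v(t,x+1) - v(t,x)$ constant. Let $\rho \colon (0,T+1) \times \T \to [0,K]$ be measurable, and let $\omega > 0$. Suppose that
    \begin{gather}
        \norm{\partial_x v - \rho}_{L^1((0,T+1) \times \T)} + \norm{\partial_t v + f(\rho)}_{L^1((0,T+1) \times \T)} \leq \omega, \label{eq:hyp1} \\
        \iint S(\rho)\partial_t\varphi + q(\rho)\partial_x\varphi\, dx\,dt \geq -\omega\Lip(\varphi) \label{eq:hyp2}
    \end{gather}
    for all $\varphi$ as in Theorem~\ref{thm:entropy}. Let $\bar v$ be given by \eqref{eq:hopf_lax} with initial value $v(0)$. Then
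    \begin{equation*}
        |v - \bar v| \leq C\omega^{2/(5p+19)} \qquad \text{on } [0,T] \times \R,
    \end{equation*}
    where $C$ may also depend on $L$.
\end{lemma}

\begin{proof}
    Set $\delta = \omega^{2/(5p+19)}$. We may assume that $\delta$ is small, since $|v - \bar v| \leq C$. A superscript $\delta$ denotes a standard mollification at scale $\delta$ which uses only later times.

    \emph{Upper bound.} Jensen's inequality and \eqref{eq:hyp1} give
    \begin{equation*}
        \partial_t v^\delta + f(\partial_x v^\delta) \leq C\omega\delta^{-2} \leq C\delta.
    \end{equation*}
    Along a line of speed $s$, the function $v^\delta$ therefore grows at a rate of at most $f^*(s) + C\delta$. By \eqref{eq:hopf_lax}, we get $v \leq \bar v + C\delta$ on $[0,T] \times \R$.

    \emph{Lower bound.} By Jensen's inequality again,
    \begin{equation} \label{eq:sub}
        \partial_t \bar v^\delta + f(\partial_x \bar v^\delta) \leq 0, \qquad |D^2 \bar v^\delta| \leq C/\delta.
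    \end{equation}
    Let $\gamma(t) = \gamma_0 t + L'(t-T)_+^2$. Here $\gamma_0 \in (0,1]$ is chosen below, and the constant $L'$ exceeds the Lipschitz constant of $v - \bar v^\delta$. The periodic function $\psi = v - \bar v^\delta + \gamma$ attains its minimum over $[0,T+1] \times \T$ at a point $\bx_0 = (t_0,x_0)$ with $t_0 \leq T + 1/2$. We will show that $t_0 \leq \delta$ for a choice of $\gamma_0$ of order $\delta$. Then $\min\psi \geq -C\delta$, and hence $v \geq \bar v - C\delta$ on $[0,T] \times \R$.

    Suppose that $t_0 > \delta$. With $\theta = \delta^{p+4}$, define
    \begin{equation*}
        \varphi(\bx) = \Bigl( \theta - \psi(\bx) + \psi(\bx_0) - \frac{|\bx - \bx_0|^2}{\delta} \Bigr)_+, \qquad \Omega = \{\varphi > 0\}.
    \end{equation*}
    The set $\Omega$ lies in the ball of radius $\sqrt{\theta\delta} < \delta$ about $\bx_0$. So $\varphi$ is an admissible test function, and $\Lip(\varphi) \leq C$. Since $\varphi(\bx_0) = \theta$, we have $|\Omega| \geq c\theta^2$. Let $\av{\cdot}$ now denote the average over $\Omega$, and set
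    \begin{equation*}
        a = \partial_t\bar v^\delta(\bx_0) - \gamma'(t_0), \qquad b = \partial_x\bar v^\delta(\bx_0), \qquad \kappa = \delta^{(p+3)/2}.
    \end{equation*}
    Note that $\sqrt{\theta/\delta} = \omega/\theta^2 = \kappa$. By \eqref{eq:hyp1} and the second bound in \eqref{eq:sub},
    \begin{equation*}
        \av{|\partial_t\varphi - a - f(\rho)|} + \av{|\partial_x\varphi - b + \rho|} \leq C\kappa.
    \end{equation*}
    Since $\nabla\varphi$ has integral zero, it follows that
    \begin{equation} \label{eq:means}
        |a + \av{f(\rho)}| + |b - \av{\rho}| \leq C\kappa.
    \end{equation}
    Dividing \eqref{eq:hyp2} by $|\Omega|$ and using the last two displays, we obtain
    \begin{equation} \label{eq:cov}
        \av{\rho\, q(\rho)} - \av{\rho}\av{q(\rho)} - \av{S(\rho)f(\rho)} + \av{S(\rho)}\av{f(\rho)} \leq C\kappa.
    \end{equation}
    The left-hand side is half the average of $\Gamma(\rho(\bx),\rho(\bx'))$ over $\Omega \times \Omega$, where
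    \begin{align*}
        \Gamma(\rho,\rho') &= (\rho - \rho')\bigl(q(\rho) - q(\rho')\bigr) - \bigl(S(\rho) - S(\rho')\bigr)\bigl(f(\rho) - f(\rho')\bigr) \\
        &= \frac12 \int_{\rho'}^{\rho}\int_{\rho'}^{\rho} \bigl(S'(\xi) - S'(\xi')\bigr)\bigl(f'(\xi) - f'(\xi')\bigr)\, d\xi\, d\xi'.
    \end{align*}
    If $f$ is not affine, then $S'' \geq c$ and \eqref{eq:p} give $\Gamma \geq c|\rho - \rho'|^{p+3}$. By \eqref{eq:cov} and H\"older's inequality, the variance of $\rho$ on $\Omega$ is then at most $C\kappa^{2/(p+3)} = C\delta$. Consequently
    \begin{equation*}
        \av{f(\rho)} \leq f(\av{\rho}) + C\delta,
    \end{equation*}
    which is trivially true for affine $f$ as well. Together with \eqref{eq:means}, this yields $a + f(b) \geq -C_0\delta$, with $C_0$ independent of $\gamma_0$. On the other hand, \eqref{eq:sub} gives $a + f(b) \leq -\gamma'(t_0) \leq -\gamma_0$. The choice $\gamma_0 = 2C_0\delta$ produces a contradiction.
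\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Define
    \begin{equation*}
        v(t,x) = \frac{1}{Nr^2} \int_0^r \int_0^r h(Nt+s, Nx+y)\, ds\,dy.
    \end{equation*}
    Then $\partial_x v \in [0,K]$, and $v(t,x+1) - v(t,x)$ is the conserved mean density. The derivatives of $v$ are averages of difference quotients of $h$ with step $r$. By \eqref{eq:flat} and Theorem~\ref{thm:entropy}, the hypotheses \eqref{eq:hyp1} and \eqref{eq:hyp2} hold with $\rho = u^N$ and a random $\omega > 0$ satisfying $\E\omega \leq C\sqrt\eps$.

    Let $\mathcal H$ be the event that no clock rings more than $C_2 r$ times in any interval $[ir,(i+1)r]$ with $ir \leq (T+2)N$. For a large constant $C_2$, it fails with probability at most $CN^2e^{-r}$. On $\mathcal H$, the function $v$ has a Lipschitz constant independent of $N$, and $|v - h^N| \leq Cr/N$. By Lemma~\ref{lem:kuznetsov} and the stability of solutions recalled in Section~\ref{subsec:cl}, on $\mathcal H$ we have
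    \begin{equation*}
        \norm{h^N - \bar h}_{L^\infty([0,T] \times [0,1])} \leq C \Bigl( \norm{h^N(0) - \bar h(0)}_{L^\infty([0,1])} + \frac rN + \omega^{2/(5p+19)} \Bigr).
    \end{equation*}
    Here we used that $h^N(0) - \bar h(0)$ vanishes at the origin and has a periodic derivative. Its values on $[0,1]$ therefore control those on any bounded interval.

    The left-hand side is always at most $C(1 + n_*/N)$, where $n_*$ is the total number of rings up to time $NT$. Since $\E n_*^2 \leq CN^4$, the complement of $\mathcal H$ contributes a negligible amount to the expectation. Finally, Jensen's inequality gives
    \begin{equation*}
        \E\,\omega^{2/(5p+19)} \leq C\eps^{1/(5p+19)} \leq CN^{-\alpha}, \qquad \alpha = \frac{1}{200(5p+19)}.
    \end{equation*}
    For $p = 1$ this is $\alpha = 1/4800$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
    By Theorem~\ref{thm:main} and the periodicity of the gradients, both $h^N - \bar h$ and $v - \bar h$ have expected supremum $O(N^{-\alpha})$ on every bounded set.

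    (i) Uniform convexity and \eqref{eq:hyp1} give, with integrals over $(0,T) \times (0,1)$,
    \begin{align*}
        c \iint |u^N - u|^2 &\leq \iint f(u^N) - f(u) - f'(u)(u^N - u) \\
        &\leq -\iint \bigl( \partial_t(v - \bar h) + f'(u)\,\partial_x(v - \bar h) \bigr) + C\omega.
    \end{align*}
    Integrate by parts. The right-hand side is at most $C(1 + |u_0|_{\BV}) \sup|v - \bar h| + C\omega$, and it remains to take expectations.

    (ii) Particles cannot overtake each other, so $h(t,X^i(t)) = h(0,X^i(0))$. The number of jumps of a particle up to time $NT$ is dominated by a Poisson variable of mean $CN$. Outside an event of exponentially small probability, whose contribution is negligible, all the points $X^i(Nt)/N$ with $t \leq T$ thus lie in a fixed bounded interval. By the maximum principle, $\partial_x\bar h \geq \inf u_0$. Hence
    \begin{equation*}
        (\inf u_0)\, \bigl| N^{-1}X^i(Nt) - x_t^i \bigr| \leq \bigl| \bar h(t, N^{-1}X^i(Nt)) - \bar h(0, N^{-1}X^i(0)) \bigr| \leq 2\sup|h^N - \bar h|,
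    \end{equation*}
    where the supremum is taken over $[0,T]$ times that interval.
\end{proof}

\section{Conclusion and future work} \label{sec:future}

We have shown that, for a convex or concave flux, the thermodynamic entropy can replace the comparison principle in the passage from a driven lattice gas to its conservation law. The method keeps the outline of the deterministic theory in \cite{orke}, an approximate entropy inequality followed by a stability lemma, but it needs neither a maximum principle nor a bound on the total variation.

We have not tried to optimize the exponent $\alpha$, and it is surely far from sharp. For deterministic initial configurations and $f'' \neq 0$, Kardar--Parisi--Zhang scaling suggests an error of order $N^{-2/3}$. Our argument does not approach this.

Propositions~\ref{prop:flat} and~\ref{prop:triangle} and Theorem~\ref{thm:entropy} do not use convexity. For a flux with inflection points, Proposition~\ref{prop:counter} shows that the particles may select shocks which violate the Kruzhkov conditions, and it would be interesting to describe the limit in that case. We also leave open systems with several conserved quantities, several space dimensions, and models whose invariant measures are not known to be Gibbs measures.

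\end{document}
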